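# The Liouville theorem for steady Navier–Stokes flows periodic in one direction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a steady solution of the three-dimensional Navier–Stokes equations which is periodic in one direction and tends to zero in the other two vanishes identically. No symmetry, smallness, decay rate or finiteness of the Dirichlet integral is assumed. More generally, a bounded periodic solution is constant as soon as its component along the periodic direction tends to zero. The proof combines a Saint-Venant energy estimate with a quantitative maximum principle for Amick's function.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, $x=(x',x_3)$ and $r=|x'|$. By a *periodic solution* we mean a smooth solution of

$$-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0\qquad\text{in }\mathbb R^3 \tag{1.1}$$

whose velocity is $1$-periodic in $x_3$. Other periods and viscosities reduce to this case by scaling. Limits at infinity are taken as $r\to\infty$, uniformly in $x_3$.

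The Liouville problem for (1.1) asks whether a solution that tends to zero at infinity must vanish. It is usually posed for *D-solutions*, those with finite Dirichlet integral. In the plane it was solved by Gilbarg and Weinberger [GW], and bounded planar solutions are constant [KNSS]. In $\mathbb R^3$ it is open; see [G, Section X.9]. We treat the intermediate domain $\mathbb R^2\times\mathbb T$. Here vortex stretching is present and, unlike in a slab with no-slip walls, $u$ satisfies no Poincaré inequality.

### Previous results

To our knowledge, the best results on $\mathbb R^2\times\mathbb T$ are the following.

* Carrillo, Pan, Zhang and Zhao [CPZZ] proved the vanishing of *axisymmetric* D-solutions tending to zero.
* Tsai [T, Theorem 1.3] proved vanishing under integral decay conditions such as $\liminf_{R\to\infty}R^{-1}\int_{R<r<2R}|u|^3=0$. This corresponds to the rate $|u|=o(r^{-1/3})$.
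* Bang, Gui, Wang and Xie [BGWX, Theorem 1.4] proved that a bounded solution is constant if one of the cylindrical components $u^\theta,u^r$ is axisymmetric, or if $ru^r\to0$, or if $\|u\|_\infty<2\pi$.
* Han, Wang and Xie [HWX] proved that bounded helically symmetric solutions are constant. They also obtained the analogues of the preceding criteria in a slab with free-slip walls, where the smallness condition is $\|u\|_\infty<\pi$.

Each of these results requires a symmetry, a rate of decay, or global smallness.

### New results

**Theorem 1.** *A periodic solution with $u\to0$ at infinity vanishes identically. More generally, a bounded periodic solution with $u_3\to0$ at infinity is constant.*

This settles the Liouville problem on $\mathbb R^2\times\mathbb T$, even without the Dirichlet condition. We also treat nonzero limits.

**Theorem 2.** *If a periodic solution tends to a constant vector $u_\infty$ that is not parallel to $e_3$, then $u\equiv u_\infty$.*

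**Corollary 3.** *Let $u$ be a bounded smooth solution of the steady Navier–Stokes equations in $\mathbb R^2\times[0,1]$, with the free-slip conditions $u_3=\partial_3u_1=\partial_3u_2=0$ on the walls. Then $u$ is constant if any one of the following holds:*

1. *$u_3\to0$ at infinity (in particular, if $u$ has a limit);*
2. *$\nabla u\in L^s$ for some $1\le s<\infty$;*
3. *$\limsup_{r\to\infty}|u|<\pi$.*

We do not decide whether every bounded periodic solution is constant. In particular, the case of a nonzero limit parallel to $e_3$ is not covered.

Write $\bar\phi=\int_0^1\phi\,dx_3$ and $\tilde\phi=\phi-\bar\phi$. Theorem 1 and Corollary 3 follow from the next statement.

**Proposition 4.** *A bounded periodic solution with $\nabla u\to0$ and $\bar u_3\to0$ at infinity is constant.*

### Method

We start from the technique that Dias and Santos [DS], following Ladyzhenskaya and Solonnikov [LS], use for flows with arbitrary flux in pipes. The convective term is absorbed by the dissipation, and the pressure is removed by solving a divergence equation. The energy in a region is then bounded in terms of the energy in a unit layer at its edge. Such Saint-Venant estimates were used for slabs in [BGWX]. We apply one to $\partial_3u$, on regions centred at distant points as in [DS, Proposition 4.2]. It shows that the flow is independent of $x_3$ up to an exponentially small error, however large $u$ is.

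For planar flows, Amick [A] observed that the function

$$\gamma=\text{head pressure}-\text{stream function}\times\text{vorticity}$$

is monotone along level curves of the vorticity; see also [KPR]. We prove an integral version of this fact which tolerates errors. Without errors, it would force the head pressure to reach its upper limit at infinity on every large circle. For a nonconstant flow, the three-dimensional strong maximum principle forbids this. To keep the contradiction in the presence of errors, we show that they are exponentially small *relative to the deficit of the head pressure*.

## 2. Preliminaries

Let $u$ be a periodic solution with $|u|\le M$, where $M\ge1$. Constants $C,c>0$ may depend on the solution. Balls $B_s(x)$ are taken in $\mathbb R^3$.

Interior estimates for the Stokes system require no bound on the pressure. By bootstrapping, all derivatives of $u$ and of $\nabla p$ are bounded; see [BGWX, Lemma 2.3]. Hence every sequence of translates of $u$ has a subsequence converging in $C^\infty_{\rm loc}$ to a bounded periodic solution.

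The pressure is periodic. Indeed, $p(x+e_3)-p(x)$ is constant. By the averaged third equation, this constant is the divergence of a bounded planar vector field. Integration over large discs shows that it is zero.

Put

$$\Omega=\operatorname{curl}u,\qquad \Phi=p+\tfrac12|u|^2,\qquad \mathcal L=-\Delta+u\cdot\nabla .$$

The following identities are classical:

$$\nabla\Phi=u\times\Omega+\Delta u,\qquad \mathcal L\Phi=-|\Omega|^2,\qquad \mathcal L\Omega=\Omega\cdot\nabla u. \tag{2.1}$$

The last one is a linear elliptic system for $\Omega$. Interior estimates give, for any smooth $\phi$,

$$|\Omega(x)|+|\nabla\Omega(x)|\le C\|\Omega\|_{L^2(B_1(x))},\qquad |\nabla\phi(x)|\le C\sup_{B_1(x)}\big(|\phi|+|\mathcal L\phi|\big). \tag{2.2}$$

We also use the Harnack inequalities [GT, Theorems 8.18 and 8.20]. Let $\phi\ge0$ in $B_8(x)$. If $\mathcal L\phi\ge0$, then $\int_{B_2(x)}\phi\le C\phi(x)$. If $\mathcal L\phi=a\phi$ with $a$ bounded, then $\sup_{B_2(x)}\phi\le C\inf_{B_2(x)}\phi$. The constants depend only on $M$ and $\|a\|_\infty$.

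**Throughout Sections 3–5 we assume that $\nabla u\to0$ at infinity.**

## 3. The Saint-Venant estimate

**Lemma 5.** *There is $\alpha>0$ such that*

$$|\tilde u|+|\nabla\tilde u|+|\nabla^2\tilde u|+|\tilde\Phi|\le Ce^{-\alpha r}.$$

*Proof.* The functions $V=\partial_3u$ and $Q=\partial_3p$ satisfy

$$-\Delta V+u\cdot\nabla V+V\cdot\nabla u+\nabla Q=0,\qquad \operatorname{div}V=0. \tag{3.1}$$

Since $\bar V=0$, on each vertical circle we have

$$4\pi^2\int_{\mathbb T}|V|^2\le\int_{\mathbb T}|\partial_3V|^2. \tag{3.2}$$

For $a\in\mathbb R^2$ and integers $1\le k\le|a|/2$, set

$$S_k=\big(a+(-k,k)^2\big)\times\mathbb T,\qquad y_k=\int_{S_k}|\nabla V|^2 .$$

On these sets $r\ge|a|/4$, so $|\nabla u|\le1$ there if $|a|$ is large. Suppose $k+1\le |a|/2$. Choose a Lipschitz cutoff $0\le\zeta(x')\le1$, equal to $1$ on $S_k$ and $0$ outside $S_{k+1}$, with $|\nabla\zeta|\le1$. Testing (3.1) with $\zeta V$ gives

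$$\int\zeta|\nabla V|^2=-\int\zeta\,(V\cdot\nabla u)\cdot V+\int\Big(\tfrac12|V|^2u-\tfrac12\nabla|V|^2+QV\Big)\cdot\nabla\zeta .$$

By (3.2), the first term on the right is absorbed by the left side. The other terms not involving $Q$ are at most $C(y_{k+1}-y_k)$.

Divide $S_{k+1}\setminus S_k$ into unit cubes $I$. On each of them $\int_IV\cdot\nabla\zeta=0$, because $\bar V=0$. By Bogovskii's theorem [G, Section III.3], there is $\varphi\in H^1_0(I)^3$ with $\operatorname{div}\varphi=V\cdot\nabla\zeta$ and $\|\varphi\|_{H^1(I)}\le C\|V\|_{L^2(I)}$. By (3.1) and (3.2),

$$\int_IQV\cdot\nabla\zeta=\int_I\Big(\nabla V:\nabla\varphi+(u\cdot\nabla V+V\cdot\nabla u)\cdot\varphi\Big)\le C\int_I|\nabla V|^2 .$$

Summing over the cubes, we obtain

$$y_k\le C(y_{k+1}-y_k),$$

with $C$ independent of $a$ and $k$. Thus $y_k\le\frac{C}{C+1}y_{k+1}$. Since $y_k\le Ck^2$, iteration gives $y_1\le Ce^{-c|a|}$.

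The Poincaré inequality in $x_3$ now gives $\|\tilde u\|_{L^2(S_1)}\le Ce^{-c|a|}$. Interpolation with the uniform bounds on higher derivatives proves the estimates for $\tilde u$. Finally, $\partial_3\Phi$ has zero vertical mean, so it equals the oscillating part of $(u\times\Omega+\Delta u)_3$. This part is exponentially small, and hence so is $\tilde\Phi$. ∎

### The averaged equations

Write $\bar u=(v,w)$ with $v=(v_1,v_2)$, and let $\nabla^\perp=(-\partial_2,\partial_1)$. Since $\operatorname{div}v=0$, there is $\psi$ on $\mathbb R^2$ with

$$v=\nabla^\perp\psi,\qquad\psi(0)=0,\qquad|\nabla\psi|\le M,\qquad|\psi|\le Mr .$$

Put $\omega=\Delta\psi$. Then $\bar\Omega=(\partial_2w,-\partial_1w,\omega)$, and $\omega\to0$ at infinity. Define

$$H=\bar\Phi-\tfrac12w^2,\qquad (f_1,f_2,f_3)=\overline{\tilde u\times\Omega},\qquad f=(f_1,f_2),\qquad L=-\Delta+v\cdot\nabla .$$

By Lemma 5,

$$|f|+|\nabla f|+|f_3|\le Ce^{-\alpha r}. \tag{3.3}$$

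We have $\bar u\times\bar\Omega=(\omega\nabla\psi+w\nabla w,\,-v\cdot\nabla w)$. Averaging the horizontal part of the first identity in (2.1) therefore gives

$$\nabla H=\omega\nabla\psi+\nabla^\perp\omega+f. \tag{3.4}$$

The vertical part of that identity and the curl of (3.4) give

$$Lw=f_3,\qquad L\omega=\partial_1f_2-\partial_2f_1 . \tag{3.5}$$

Amick's function $\gamma=H-\psi\omega$ satisfies

$$\nabla\gamma=\nabla^\perp\omega-\psi\nabla\omega+f. \tag{3.6}$$

## 4. A maximum principle for Amick's function

In this section all functions are defined on $\mathbb R^2$. For $\sigma=\pm1$ and $\Lambda\ge0$, let

$$m^\sigma_\Lambda(R)=\max_{r=R}\big(\sigma\gamma-\Lambda|\omega|\big).$$

**Lemma 6.** *Let $R\ge1$ and $0\le\Lambda\le R^2$. Put*

$$E=\{r>R:\ \sigma\gamma-\Lambda|\omega|>m^\sigma_\Lambda(R)\},\qquad K=\sup_{E\cap\{r\le R+2\}}\big(|\nabla\omega|+|f|\big),$$

*with $\sup\emptyset=0$. Then for $R\le R'\le R+1$,*

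$$m^\sigma_\Lambda(R')\le m^\sigma_\Lambda(R)+CR^2K^{1/2}\|f\|_{L^2(E)}^{1/2},$$

*where $C$ depends only on $M$.*

*Proof.* Let $g=(\sigma\gamma-\Lambda|\omega|-m^\sigma_\Lambda(R))_+$ for $r\ge R$, and $g=0$ for $r<R$. This function is locally Lipschitz, and $E=\{g>0\}$.

For $\varepsilon>0$, the function $\omega_\varepsilon=\operatorname{sgn}(\omega)(|\omega|-\varepsilon)_+$ is Lipschitz. It has compact support because $\omega\to0$. Hence the integral of the Jacobian $\nabla^\perp\omega_\varepsilon\cdot\nabla g$ vanishes. By (3.6),

$$0=\int_{\mathbb R^2}\nabla^\perp\omega_\varepsilon\cdot\nabla g=\sigma\int_{E\cap\{|\omega|>\varepsilon\}}\big(|\nabla\omega|^2+f\cdot\nabla^\perp\omega\big).$$

Apply the Cauchy–Schwarz inequality and let $\varepsilon\to0$. Since $\nabla\omega=0$ a.e. on $\{\omega=0\}$, we get

$$\int_E|\nabla\omega|^2\le\int_E|f|^2 .$$

On $\{r\le R+2\}$, (3.6) gives $|\nabla g|\le CR^2(|\nabla\omega|+|f|)\mathbf 1_E$ a.e. Therefore

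$$\int_{r<R+2}|\nabla g|^4\le CR^8K^2\|f\|_{L^2(E)}^2 .$$

A closed unit disc centred on the circle $r=R'$ lies in $\{r\le R+2\}$ and contains a zero of $g$. Morrey's inequality on this disc completes the proof. ∎

We always have $K\le C$ and, by (3.3), $\|f\|_{L^2(E)}\le Ce^{-\alpha R/2}$. Apply Lemma 6 at the radii $R,R+1,\dots$ with $\Lambda$ fixed, and sum the errors. This gives

$$m^\sigma_\Lambda(R')\le m^\sigma_\Lambda(R)+Ce^{-cR}\qquad(R'\ge R\ge1,\ \ 0\le\Lambda\le R^2). \tag{4.1}$$

Taking $\Lambda=0$ and both signs shows that $\gamma$ is bounded. Define

$$\gamma^*=\limsup_{r\to\infty}\gamma,\qquad \mu(R)=\max_{r=R}\big(\gamma-R^2|\omega|\big).$$

In (4.1), take $\sigma=1$ and $\Lambda=R^2$, and let $R'\to\infty$. Since $\omega\to0$,

$$\mu(R)\ge\gamma^*-Ce^{-cR}. \tag{4.2}$$

We have not assumed that the pressure is bounded. The next lemma supplies the control that we need.

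**Lemma 7.** *The function $H$ is bounded, and $\limsup_{r\to\infty}H\le\gamma^*$.*

*Proof. Step 1: boundedness.* It suffices to bound $q=\psi\omega=H-\gamma$. Let $\langle\cdot\rangle_D$ denote the mean over a disc $D$ with centre $x'$ and radius $\rho$. The field $\nabla^\perp\omega$ has zero flux through every circle. Differentiating the circular means of $H$ and using (3.4), we obtain

$$|H(x')-\langle H\rangle_D|\le\rho\sup_D\big(M|\omega|+|f|\big). \tag{4.3}$$

Suppose $\psi(x')\ne0$, and choose $\rho=|\psi(x')|/(8M)\le|x'|/8$. On $D$ we have $7M\rho\le|\psi|\le9M\rho$. Hence $M\rho|\omega|\le|q|/7$ on $D$, and $\rho|f|\le C$ there by (3.3). Integration by parts gives

$$|\langle q\rangle_D|=|\langle\psi\Delta\psi\rangle_D|\le M^2+\frac2\rho\cdot9M\rho\cdot M=19M^2 .$$

Since $\gamma$ is bounded, (4.3) yields $|q(x')|\le C+\frac17\sup_D|q|$. Thus

$$\sup_{r\le R}|q|\le C+\tfrac17\sup_{r\le2R}|q| .$$

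Because $|q|\le Cr$, iteration shows that $q$ is bounded.

*Step 2: rescaling.* Suppose that $H^*:=\limsup H>\gamma^*$. Choose $a_k\in\mathbb R^2$ with $|a_k|\to\infty$ and $H(a_k)\to H^*$. Then $\liminf q(a_k)>0$. Since $\omega\to0$, it follows that $d_k=|\psi(a_k)|\to\infty$. For $|y|<1/(2M)$, define

$$\psi_k(y)=\frac{\psi(a_k+d_ky)}{\psi(a_k)},\qquad (H_k,\gamma_k,\omega_k,F_k)(y)=(H,\gamma,\omega,d_kf)(a_k+d_ky).$$

We have $|a_k+d_ky|\ge|a_k|/2$, so $\omega_k\to0$ and $F_k\to0$ uniformly. Also $\frac12\le\psi_k\le\frac32$, $|\nabla\psi_k|\le M$, and

$$\psi_k\Delta\psi_k=H_k-\gamma_k,\qquad \nabla H_k=\Delta\psi_k\,\nabla\psi_k+\nabla^\perp\omega_k+F_k .$$

By Step 1, $H_k$ and $\Delta\psi_k$ are uniformly bounded. Moreover, $\Delta H_k$ is the divergence of a uniformly bounded field, so the $H_k$ are locally uniformly Hölder continuous. Along a subsequence, $H_k\to\mathcal H$ locally uniformly, $\psi_k\to\Psi$ in $C^1_{\rm loc}$, and $\Delta\psi_k\to\Delta\Psi$ weakly-$*$ in $L^\infty$. In the limit,

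$$\nabla\mathcal H=\Delta\Psi\,\nabla\Psi,\qquad \mathcal H\le\mathcal H(0)=H^*,\qquad\Psi\Delta\Psi\ge\mathcal H-\gamma^* .$$

In particular $\mathcal H$ is Lipschitz, and $\Delta\Psi\ge\kappa$ a.e. on a small disc about $0$, for some $\kappa>0$.

*Step 3: contradiction.* Choose a smooth cutoff $0\le\zeta\le1$ supported in that disc and equal to $1$ near $0$. For large $N$, let $G=e^{N(\mathcal H-H^*)}\le1$. Integrating $\operatorname{div}(G\zeta^6\nabla\Psi)$ gives

$$\int G\zeta^6\,\Delta\Psi\,(1+N|\nabla\Psi|^2)=-6\int G\zeta^5\,\nabla\zeta\cdot\nabla\Psi .$$

By Young's inequality,

$$6\zeta^5|\nabla\zeta||\nabla\Psi|\le\kappa N\zeta^6|\nabla\Psi|^2+\frac CN\zeta^4\le\kappa N\zeta^6|\nabla\Psi|^2+\frac\kappa2\zeta^6+\frac C{N^3}.$$

Hence $\int G\zeta^6\le CN^{-3}$. But $\mathcal H$ is Lipschitz, so $G\ge c$ on $\{|y|<1/N\}$, and $\int G\zeta^6\ge cN^{-2}$. This is impossible for large $N$. ∎

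## 5. Proof of Proposition 4

Assume now also that $w\to0$, and suppose that $u$ is not constant. Add a constant to $p$ so that $\gamma^*=0$.

Since $\Phi=H+\frac12w^2+\tilde\Phi$, Lemmas 5 and 7 give $\limsup\Phi\le0$. Put $h=-\Phi$, so that $\mathcal Lh=|\Omega|^2$. The maximum principle gives $h\ge0$. If $h$ vanished somewhere, the strong maximum principle would give $h\equiv0$ and $\Omega\equiv0$. Then $u$ would be bounded and harmonic, hence constant. Therefore $h>0$.

**Lemma 8.** *We have $h(y)\le Ch(x)$ whenever $|x-y|\le2$. Consequently $h\ge ce^{-\lambda r}$ for some $\lambda>0$.*

*Proof.* Take $0\le\zeta\in C_c^\infty(B_2(x))$, a translate of a fixed cutoff, with $\zeta=1$ on $B_1(x)$. By (2.2) and the weak Harnack inequality,

$$|\Omega(x)|^2\le C\int\zeta|\Omega|^2=C\int h\,(-\Delta\zeta-u\cdot\nabla\zeta)\le C\int_{B_2(x)}h\le Ch(x).$$

Thus $\mathcal Lh=ah$ with $a=|\Omega|^2/h$ bounded, and the Harnack inequality applies. ∎

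**Lemma 9.** *With $\alpha$ as in Lemma 5, $\ |\Omega|+|\nabla\Omega|\le Ce^{\alpha r/4}h$.*

*Proof. Step 1: a barrier.* We use the standard construction of a positive solution from a Hardy inequality. Let $A_k=\{1<r<k\}\subset\mathbb R^2\times\mathbb T$ and $\phi\in H^1_0(A_k)$. Along almost every horizontal ray, $|\phi(r)|^2\le\log r\int_1^k|\partial_s\phi|^2s\,ds$. Since $\int_1^\infty r^{-3}\log r\,dr=\frac14$,

$$\int r^{-4}\phi^2\le\tfrac14\int|\nabla\phi|^2 .$$

Also $\int(u\cdot\nabla\phi)\phi=0$. By the Lax–Milgram theorem, there is $\phi_k\in H^1_0(A_k)$ with $(\mathcal L-r^{-4})\phi_k=r^{-4}$. Testing with its negative part gives $\phi_k\ge0$. Testing with $\phi_k$ gives $\|\nabla\phi_k\|_2\le C$, uniformly in $k$.

Let $\phi$ be a subsequential weak limit in $H^1_{\rm loc}$. Modifying $1+\phi$ in $\{r<2\}$, we obtain a smooth function $b\ge1$ on $\mathbb R^2\times\mathbb T$ with $\mathcal Lb=r^{-4}b$ for $r\ge2$. By the Harnack inequality, $b(y)\le Cb(x)$ for $|x-y|\le2$. After increasing $\lambda$, we have $b\le Ce^{\lambda r}$.

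Fix $\delta\in(0,1)$ with $2\lambda\delta\le\alpha/4$. For $0<\varepsilon<1$, put

$$Y=(h+\varepsilon)^{1-\delta}b^\delta,\qquad X=\sup\frac{|\Omega|}{Y}.$$

Here $X<\infty$, because $Y\ge\varepsilon^{1-\delta}$. The function $(s,t)\mapsto s^{1-\delta}t^\delta$ is concave and increasing in each variable, and $\mathcal Lh\ge0$. Hence

$$\mathcal LY\ge\delta r^{-4}Y\qquad(r\ge2). \tag{5.1}$$

Moreover $Y(y)\le CY(x)$ for $|x-y|\le2$, uniformly in $\varepsilon$. So (2.2) gives

$$|\Omega|+|\nabla\Omega|\le CXY, \tag{5.2}$$

and the same bound holds for vertical averages.

We shall bound $X$ independently of $\varepsilon$. Below, $R\ge2$, and $C_R,\eta_R$ denote positive quantities independent of $\varepsilon$, with $\eta_R\to0$ as $R\to\infty$. They may change from line to line.

*Step 2: the mean vorticity.* By (3.5),

$$\mathcal Lw=f_3+\tilde u\cdot\nabla w,\qquad\mathcal L\omega=\partial_1f_2-\partial_2f_1+\tilde u\cdot\nabla\omega .$$

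Recall that $(f,f_3)=\overline{\tilde u\times\Omega}$ and $|\nabla w|\le|\bar\Omega|$. Lemma 5, (5.2) and (5.1) give

$$|\mathcal Lw|+|\mathcal L\omega|\le Ce^{-\alpha r}XY\le\eta_RX\,\mathcal LY\qquad(r\ge R).$$

Both $w$ and $\omega$ tend to zero at infinity. On $r=R$ they are bounded by $C_RY$, since $Y\ge h^{1-\delta}>0$. By the maximum principle, $|w|+|\omega|\le(C_R+\eta_RX)Y$ for $r\ge R$. The gradient estimate in (2.2), applied to $w$, then yields

$$|\bar\Omega|\le(C_R+\eta_RX)Y\qquad(r\ge R+1). \tag{5.3}$$

*Step 3: the oscillating vorticity.* Put $F=\Omega\cdot\nabla u-\tilde u\cdot\nabla\Omega$. By (2.1),

$$(-\Delta+\bar u\cdot\nabla)\tilde\Omega=\tilde F .$$

Since $\nabla u\to0$ and $\tilde u\to0$, (5.2) gives $|\tilde F|\le\eta_RXY$ for $r\ge R$. Let $n(x')=\|\tilde\Omega(x',\cdot)\|_{L^2(\mathbb T)}$. Multiplying by $\tilde\Omega$ and integrating over $\mathbb T$, we find on $\{n>0\}$ that

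$$nLn-|\nabla n|^2+\int_{\mathbb T}|\nabla_{x'}\tilde\Omega|^2+\int_{\mathbb T}|\partial_3\tilde\Omega|^2=\int_{\mathbb T}\tilde F\cdot\tilde\Omega .$$

The first integral is at least $|\nabla n|^2$, and the second is at least $4\pi^2n^2$. Also $|\tilde u\cdot\nabla n|\le Ce^{-\alpha r}XY$. Therefore

$$\mathcal Ln+4\pi^2n\le\eta_RXY\qquad\text{on }\{r\ge R,\ n>0\}. \tag{5.4}$$

Choose $C_R$ so that $n\le C_RY$ on $r=R$. The function $n-(C_R+\eta_RX)Y$ is then nonpositive on $r=R$ and near infinity. At a positive interior maximum we would have $\mathcal Ln\ge0$, by (5.1), and $n>\eta_RXY$. This contradicts (5.4). Thus

$$n\le(C_R+\eta_RX)Y\qquad(r\ge R). \tag{5.5}$$

*Step 4: absorption.* By (2.2), (5.3) and (5.5), we have $|\Omega|\le(C_R+\eta_RX)Y$ for $r\ge R+2$. On the remaining compact set, $|\Omega|\le C_RY$. Hence $X\le C_R+\eta_RX$.

Fix $R$ with $\eta_R\le\frac12$. Then $X\le C$ independently of $\varepsilon$. Letting $\varepsilon\to0$ in (5.2), we conclude that

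$$|\Omega|+|\nabla\Omega|\le C(b/h)^\delta h\le Ce^{2\lambda\delta r}h\le Ce^{\alpha r/4}h .\qquad∎$$

**End of the proof of Proposition 4.** By the definition of $H$ and Lemma 8,

$$H=-\bar h-\tfrac12w^2\le-\bar h\le-ce^{-\lambda r}. \tag{5.6}$$

In particular $\bar h\le|H|$. Lemmas 5 and 9 therefore give

$$|\nabla\omega|\le Ce^{\alpha r/4}|H|,\qquad|f|\le Ce^{-3\alpha r/4}|H| . \tag{5.7}$$

Let $R$ be so large that $R+2\le R^2/M$. On $\{r\le R^2/M\}$ we have $|\psi|\le R^2$, and hence

$$\gamma-R^2|\omega|\le\gamma+\psi\omega=H . \tag{5.8}$$

By (5.6) and (5.8),

$$\mu(R)\le-ce^{-\lambda R}<0 . \tag{5.9}$$

Apply Lemma 6 with $\sigma=1$ and $\Lambda=R^2$. On $E\cap\{r\le R^2/M\}$, (5.8) gives $\mu(R)<H<0$, so $|H|\le|\mu(R)|$ there. Use (5.7) on this part of $E$, and (3.3) on the rest. We obtain

$$K\le Ce^{\alpha R/4}|\mu(R)|$$

and

$$\|f\|_{L^2(E)}\le Ce^{-\alpha R/2}|\mu(R)|+Ce^{-\alpha R^2/(2M)}\le Ce^{-\alpha R/2}|\mu(R)| ,$$

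where the last inequality uses (5.9). Lemma 6 now yields

$$\mu(R+1)\le m^{+1}_{R^2}(R+1)\le\big(1-CR^2e^{-\alpha R/8}\big)\mu(R).$$

Choose $R_0$ so large that the factor in parentheses exceeds $\frac12$ for $R\ge R_0$. The product of these factors over $R=R_0,R_0+1,\dots$ converges to a positive number $c_0$. Therefore

$$\mu(R_0+k)\le c_0\,\mu(R_0)<0\qquad\text{for every }k\ge0 .$$

But (4.2), with $\gamma^*=0$, says that $\mu(R)\ge-Ce^{-cR}$. This contradiction proves Proposition 4. ∎

## 6. Proofs of Theorem 1 and Corollary 3

**Proof of Theorem 1.** We first show that a bounded periodic solution $(U,P)$ with $U_3\equiv0$ is constant. We use the translation argument of [KNSS].

By (2.1), the function $\xi=\partial_1U_2-\partial_2U_1$ satisfies $-\Delta\xi+U\cdot\nabla\xi=0$. Suppose that $m=\sup|\xi|>0$. After passing to a limit of translates, we may assume that the supremum is attained. Then $\xi\equiv\pm m$ by the strong maximum principle. Stokes' formula on a horizontal disc of radius $R$ gives $\pi R^2m\le2\pi R\|U\|_\infty$, which fails for large $R$.

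Hence $\xi=0$. On each horizontal plane, $(U_1,U_2)$ is bounded, divergence free and curl free, so $U=U(x_3)$. The equations reduce to $\partial_3^2U=\nabla P$ and $\partial_3P=0$. Thus $\partial_3^3U=0$, and periodicity makes $U$ constant.

Now let $u$ be bounded with $u_3\to0$. Every limit of translates of $u$ along a sequence with $r\to\infty$ has zero third component, and so is constant. It follows that $\nabla u\to0$. Since also $\bar u_3\to0$, Proposition 4 shows that $u$ is constant. If $u\to0$, then $u$ is automatically bounded, and the constant is zero. ∎

**Proof of Corollary 3.** Reflect $u_1,u_2,p$ evenly and $u_3$ oddly across the walls. This gives a bounded weak solution in $\mathbb R^3$, hence a smooth one. It has period $2$, and its third component has zero vertical mean. Replace it by $2u(2x)$, which has period $1$.

In case 1, Theorem 1 applies. In case 2, $\nabla u$ is uniformly continuous and lies in $L^s$, so $\nabla u\to0$. In case 3, every limit of translates at infinity has supremum norm less than $2\pi$, and so is constant by [BGWX, Theorem 1.4(d)]. Again $\nabla u\to0$. In the last two cases, Proposition 4 completes the proof. ∎

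## 7. Proof of Theorem 2

After a rotation about the $x_3$-axis, $u_\infty=(\ell,0,w_\infty)$ with $\ell>0$. The solution is bounded, and $\nabla u\to0$ by interpolation. Thus Sections 3 and 4 apply. In particular, $H$ is bounded by Lemma 7. Put $W=w-w_\infty$. We show that $u-u_\infty\in L^4$ and then use the energy identity.

**Step 1: decay outside a sector.** Let $\beta=e^{\nu(4x_1-r)}$ with $0<\nu\le\min(\ell/25,\alpha/5)$, and let $e_r=x'/r$. Then $\beta\ge e^{-\alpha r}$, and for large $r$,

$$\frac{L\beta}\beta=\nu\,v\cdot(4e_1-e_r)-\nu^2|4e_1-e_r|^2+\frac\nu r\ge2\nu\ell-25\nu^2\ge\nu\ell .$$

Since $\omega,W\to0$, the maximum principle with (3.3) and (3.5) gives $|\omega|+|W|\le C\beta$. Interior estimates give $|\nabla\omega|\le C\beta$, and then $|\nabla H|\le C\beta$ by (3.4).

On the sector $\Gamma=\{x_1\le r/8\}$ we have $\beta\le e^{-\nu r/2}$. Integrating $\nabla H$ along rays and circular arcs shows that $H$ converges exponentially to a constant in $\Gamma$. Normalize $p$ so that this constant is zero. Then

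$$|\omega|+|W|+|H|\le Ce^{-cr}\qquad\text{in }\Gamma .$$

**Step 2: an integrability criterion.** *Let $\phi$ be smooth and bounded on $\mathbb R^2$, with $|\phi|\le Ce^{-cr}$ in $\Gamma$. Suppose that $|L\phi|\le A|\nabla\phi|^2+F$, where $A\ge1$ is constant and $0\le F\in L^1$. Then $\nabla\phi\in L^2$ and $\phi\in L^4$.*

To prove this, put $\theta=e^{2A|\phi|}-1$. By Kato's inequality, in the sense of distributions,

$$L\theta\le2Ae^{2A|\phi|}\big(|L\phi|-2A|\nabla\phi|^2\big)\le CF-|\nabla\phi|^2 .$$

For $s\in\mathbb R$, let $\zeta(x_1)=(1+e^{\ell(x_1-s)/4})^{-1}$. Then $\zeta'<0$ and $|\zeta''|\le\frac\ell4|\zeta'|\le C\zeta$. The product $\theta\zeta$ decays exponentially in every direction, so a cutoff argument allows us to test with $\zeta$. This gives

$$\int\zeta|\nabla\phi|^2+\int\theta\,|\zeta'|\Big(v_1-\frac\ell4\Big)\le C,$$

with $C$ independent of $s$. Outside a compact set, $v_1\ge\ell/2$. It follows that $\nabla\phi\in L^2$, and that $\int_{\Sigma_s}|\phi|\le C$ on every strip $\Sigma_s=\{s<x_1<s+1\}$.

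Let $a(x_2)=\int_s^{s+1}\phi\,dx_1$. Use the boundedness of $\phi$, the Poincaré inequality in $x_1$, and the one-dimensional inequality $\|a\|_4^4\le C\|a\|_1^2\|a'\|_2^2$. They give

$$\int_{\Sigma_s}\phi^4\le C\int_{\Sigma_s}|\phi-a|^2+C\|a\|_4^4\le C\int_{\Sigma_s}|\nabla\phi|^2 .$$

Summing over $s\in\mathbb Z$ proves the criterion.

**Step 3: $\omega,W,H\in L^4$.** By (3.3) and (3.5), the criterion applies to $\omega$ and $W$. In particular, $\nabla\omega\in L^2$. From (3.4),

$$LH=-\omega^2-\operatorname{div}f+v\cdot f,\qquad|v||\omega|\le|\nabla H|+|\nabla\omega|+|f| .$$

Since $|v|\ge\ell/2$ outside a compact set, the criterion also applies to $H$.

**Step 4: $v-\ell e_1\in L^4$.** Let $Z=v_1-iv_2$, $\partial=\frac12(\partial_1-i\partial_2)$ and $\bar\partial=\frac12(\partial_1+i\partial_2)$. Then $\bar\partial Z=-i\omega/2$, and (3.4) becomes

$$\bar\partial(Z^2-\ell^2)=-2\,\partial(H+i\omega)+f_1-if_2 .$$

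The Beurling transform $\mathcal B$ is bounded on $L^4$ and satisfies $\bar\partial\mathcal B=\partial$. By (3.3), the Cauchy transform of $f_1-if_2$ is $O((1+r)^{-1})$, so it also lies in $L^4$. Hence $Z^2-\ell^2$ is the sum of an $L^4$ function and an entire function.

Since $Z\to\ell$, the means of this entire function over unit discs tend to zero at infinity, so it vanishes. Thus $Z^2-\ell^2\in L^4$. As $Z+\ell\to2\ell\ne0$, we get $Z-\ell\in L^4$.

**Step 5: the energy identity.** By Steps 3 and 4 and Lemma 5, the functions

$$U=u-u_\infty,\qquad \Pi=p+\tfrac12\ell^2=H+\tilde\Phi+\tfrac12\big(w^2+\ell^2-|u|^2\big)$$

belong to $L^4(\mathbb R^2\times\mathbb T)$. Let $\chi_R(x')=\chi(x'/R)$, where $\chi\ge0$ is smooth, equal to $1$ for $r\le1$ and $0$ for $r\ge2$. Testing (1.1) with $\chi_RU$ gives, for $R\ge1$,

$$\begin{aligned}\int\chi_R|\nabla u|^2&=\int\Big(\tfrac12|U|^2(\Delta\chi_R+u\cdot\nabla\chi_R)+\Pi\,U\cdot\nabla\chi_R\Big)\\&\le\frac CR\int_{R<r<2R}\big(|U|^2+\Pi^2\big)\le C\Big(\int_{r>R}\big(|U|^4+\Pi^4\big)\Big)^{1/2}.\end{aligned}$$

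The right side tends to zero as $R\to\infty$. Hence $u\equiv u_\infty$. ∎
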